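\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newenvironment{proof}{{\bf Proof}:}{\hfill$\square$\vskip 4mm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{{\cal O}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cH}{{\cal H}}
\newcommand{\oC}{\overline C}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{On the integrality of instanton numbers at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a one-parameter family of Calabi-Yau threefolds over $\Q$ with $b_3=4$ we prove that the instanton numbers, summed over the maximal degeneracy points of a given degree, are integers. No prime is inverted and nothing is assumed about the reduction of the family. If there is only one such point, this is the integrality conjecture. The numbers of a single point are $p$-integral at every prime of good reduction, including $2$ and $3$, and at every prime where the mirror map is integral.
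\end{abstract}

\begin{center}{\large\bf Introduction}\end{center}

Consider a family of Calabi-Yau threefolds with $b_3=4$ over a curve defined over $\Q$. At a point $a$ of maximal degeneracy its periods define a canonical coordinate $q$ and instanton numbers $n_d$. When the monodromy is small, the $n_d$ and the coefficients of $q$ are conjectured to be integers ([COGP], [M], [LY]).

Stienstra [Sti] and Kontsevich, Schwarz and Vologodsky [KSV] approached the question through the crystalline Frobenius. Vologodsky [Vo] showed that $n_d\in\Z[1/N]$ if $6$ divides $N$, the family is semi-stable over $\Z[1/N]$ along $a$, and $q'(0)$ is rational. His proof assumes that motivic vanishing cycles commute with realizations. Beukers and Vlasenko [BV] gave an elementary proof for some explicit families; for the quintic it covers $p>5$. At all primes, the integrality of $q$ is known for many hypergeometric families ([LY], [KR]). The integrality of $n_d$ follows from the work of Ionel and Parker [IP] when a mirror theorem such as [G] is available.

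We prove a statement with $N=1$ for every family: the sum of the $n_d$ over all maximal degeneracy points with a given value of the Yukawa function is an integer. We also remove from the theorem of [Vo] on instanton numbers the restriction on small primes, the semi-stability, the rationality of $q'(0)$ and the motivic assumption. We do not prove the conjecture for one point among several with the same value, at a bad prime where they collide. In the generality in which we work that statement is false (see 4.3).

The proof has two ingredients. The first is an analog of {\it Tate's uniformization}. Fix any prime $p$ and consider the locus in the $p$-adic analytic base where the fiber has maximally degenerate reduction. We show that $q$ continues to a finite map from a component of this locus to the open unit disk. This map replaces the integral model.

The second is a {\it divisibility property of Kummer classes}, which replaces Fontaine-Laffaille theory. The product $\prod(1-q^d)^{-d^2n_d}$ is, up to a monomial, an extension class in the $p$-adic \'etale cohomology of the family. This shows only that $d^2n_d\in\Z_p$. But the class lifts to the tensor square of the Kummer sheaf of $q$, as the class of $1-q$ does in the theory of polylogarithms [BD]. We show that this forces $n_d\in\Z_p$.

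Several ideas are borrowed. The reading of $q$ and of the Yukawa function as extension classes is Deligne's [D]. The use of 1-motives to determine $q'(0)$ is from [Vo]. The parameter constructed in 3.1 is modeled on the non-archimedean periods of [KS] and the $p$-adic intermediate Jacobians of [RX]. The argument of 3.3 follows Scholze's treatment of the ordinary locus in [S2].

Section 1 states the results. Section 2 describes $q$ and the Yukawa function algebraically. Section 3 develops the two ingredients. Section 4 compares the complex and $p$-adic constructions and completes the proofs.

\section{Definitions and statements of the results}

{\bf 1.1. Cusps and canonical coordinates.} Let $\oC$ be a smooth projective connected curve over $\Q$, $S\subset\oC$ a finite set, and $C=\oC-S$. Let $\pi:X\to C$ be smooth and proper, with geometrically connected fibers of dimension $3$ and $b_3=4$. The triviality of the canonical bundle will not be needed.

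We fix a {\it lattice} $V\subset R^3\pi_*\Q$. By this we mean a local system of free $\Z$-modules of rank $4$ on $C(\CC)$, unimodular for a rational multiple $\langle\,,\rangle$ of the cup product, such that each $V_\ell=V\otimes\Z_\ell$ is an \'etale subsheaf of $R^3\pi_*\Q_\ell$ on $C$. The standard choice, and the one made in [Vo], is the image of $R^3\pi_*\Z$.

For $b\in S(\overline\Q)$ let $T_b$ be the local monodromy and $N_b$ the logarithm of its unipotent part. We call $b$ a {\it cusp} if $N_b^3\neq0$, and we assume that a cusp exists. The Hodge numbers of $V$ are then $1,1,1,1$. At a cusp one of $\pm T_b$ is unipotent. Put $V^i=\ker N_b^{i+1}$ and $\gr^i=V^i/V^{i-1}$. The maps $\gr^1\to\gr^0$ and $\gr^2\to\gr^1$ induced by $N_b$ have finite cokernels, whose orders we denote by $k_b$ and $m_b$. The cusp is {\it small} if $k_b=1$.

Choose a basis $\delta_1,\delta_2$ of $V^1$ with $N_b\delta_2=k_b\delta_1$, and a local generator $\omega$ of $\pi_*\Omega^3_{X/C}$. The canonical coordinate
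$$q_b=\exp\Big(2\pi i\,\frac{\langle\delta_2,\omega\rangle}{\langle\delta_1,\omega\rangle}\Big)$$
is holomorphic near $b$ and vanishes there to order $k_b$ ([M], [Vo]).

{\bf 1.2. Instanton numbers.} With $\theta=q_b\,d/dq_b$, the Yukawa function is
$$Y_b=\pm(2\pi i)^3\,\frac{\langle\omega,\nabla_\theta^3\omega\rangle}{\langle\delta_1,\omega\rangle^2}.$$
By the nilpotent orbit theorem it is holomorphic at $b$, and we choose the sign so that its value there is
$$\rho(b)=m_b/k_b .$$
We call $\rho(b)$ the {\it degree} of the cusp. It depends only on $T_b$. The instanton numbers $n_d(b)$ are defined by
\begin{equation}\label{inst}
\sum_{x:\;q_b(x)=q}Y_b(x)=m_b+\sum_{d\geq1}n_d(b)\,d^3\frac{q^d}{1-q^d},
\end{equation}
where $x$ runs over the $k_b$ solutions near $b$. For a small cusp this is the usual definition.

{\bf 1.3. Main results.}

\begin{theorem}\label{th1}
For all $\rho$ and $d$, the sum of $n_d(b)$ over the cusps $b$ of degree $\rho$ is an integer. In particular, if no other cusp has the same degree as the cusp $a$, then $n_d(a)\in\Z$ for all $d$.
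\end{theorem}

This follows from a finer statement at each prime $p$. Fix $\overline\Q\subset\overline\Q_p\simeq\CC$, and let $\oC^{an}$ be the Berkovich curve over $\Q_p$. We call $x\in C^{an}$ {\it special} if it is a closed point of $C_{\Q_p}$ or a point of type 2. Its completed residue field $\cH(x)$ then has a discrete valuation $v$, normalized by $v(p)=1$.

For $\ell\ne p$, the inertia group of $\cH(x)$ defines a monodromy operator $N(x)$ on $V_{\ell,x}\otimes\Q$. We normalize it by means of $v$, so that it is unchanged by finite extensions. We call $x$ {\it degenerate} if $N(x)^3\neq0$. By 3.1 this does not depend on $\ell$. The {\it domain} of a cusp is its largest connected open neighborhood in $\oC^{an}$ in which all special points are degenerate. Let $D$ be the open unit disk over $\Q_p$.

\begin{theorem}\label{th2}
Let $p$ be any prime and $\Omega$ the domain of a cusp.

a) The canonical coordinates at the cusps in $\Omega$ are germs of one finite morphism $q:\Omega\to D$, which has no other zeros.

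b) All cusps in $\Omega$ have the same degree. At the other points $b$ of $S\cap\Omega$ one has $T_b=\pm1$.

c) For every $d$, the sum of $n_d(b)$ over the cusps $b\in\Omega(\overline\Q_p)$ lies in $\Z_p$.
\end{theorem}

\begin{theorem}\label{th3}
Let $a\in\oC(\Q)$ be a small cusp and $t\in\Q(\oC)$ a local parameter at $a$. Then $q_a\in\Q[[t]]$ and $n_d(a)\in\Q$. In a) and b) let $p$ be any prime such that $t$ is a coordinate along $a$ on a smooth model of $\oC$ over $\Z_p$, not necessarily proper.

a) If the residue disk of $a$ contains no other point of $S$, and $X$ extends to a smooth proper scheme over $\Z_p((t))$, then $q_a\in t\,\Z_p[[t]]^*$.

b) If $q_a\in t\,\Z_p[[t]]^*$, then $n_d(a)\in\Z_p$ for all $d$.

c) Suppose that the Kodaira-Spencer map $F^3\to F^2/F^3\otimes\Omega^1_C$ has no zeros on $C$ and that $T_b\neq\pm1$ for all $b\in S$. Then $n_d(a)\in\Z[1/\delta!]$, where $\delta=\sum_{\rho(b)=\rho(a)}k_b$.

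d) Suppose that no other cusp has degree $\rho(a)$, that $t:\oC\to\mathbb P^1$ is an isomorphism, and that $T_\infty\neq\pm1$. Scale $t$ so that $q_a'(0)=1$. Then $q_a\in\Z[[t]]$.
\end{theorem}

Parts a) and b) contain the theorem of [Vo] on instanton numbers. The quintic family has a single cusp, so Theorem \ref{th1} and part d) replace the value $N=30$ of [Vo] by $N=1$.

\section{Hodge Theory}

In this section $b$ is a cusp with field of definition $F_0\subset\CC$, and $t$ is a local parameter at $b$ over $F_0$.

{\bf 2.1. Standard bases.} A {\it standard basis} of $H^3_{DR}(X/C)$ is a basis $e_0,\dots,e_3$ such that
$$e_i\in F^i,\qquad\nabla e_0=0,\qquad\nabla e_i=\eta_i\,e_{i-1}\quad(i=1,2,3)$$
for some 1-forms $\eta_i$. The limit Hodge structure is of Hodge-Tate type, so near $b$ the flag $V^\cdot$ is opposite to $F^\cdot$. Lifting horizontal generators of $\gr^i$ to $F^i$ gives a standard basis over $\CC((t^{1/2}))$, in which the $\eta_i$ have simple poles with nonzero residues [D].

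Over this field a standard basis is unique up to multiplying its members by constants. Indeed, since $N_b$ is a single Jordan block, the horizontal sections of the quotient by $e_0,\dots,e_{i-1}$ form a line, and $F^i$ maps isomorphically onto this quotient. We normalize the $\eta_i$ to have residue $1$. They are then unique, so they lie in $F_0[[t]]\,dt/t$.

The pairings $\langle e_0,e_3\rangle$ and $\langle e_1,e_2\rangle$ are constant, and $\langle e_1,e_3\rangle=0$. Differentiating the last relation gives $\eta_3=\eta_1$. The horizontal sections of $V^1\otimes\CC$ are spanned by $e_0$ and $e_1-(\int\eta_1)e_0$. Taking $\omega=e_3$ in 1.1 and 1.2, we find
\begin{equation}\label{eta}
\dlog q_b=k_b\,\eta_1,\qquad Y_b=\rho(b)\,\eta_2/\eta_1 .
\end{equation}

{\bf 2.2. The leading coefficient.} Whenever $V_\ell$ carries a flag $V_\ell^0\subset\dots\subset V_\ell^3$ with free quotients $\gr^i$ of rank one, we write
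$$\epsilon=\gr^0,\qquad\chi=\Hom(\gr^1,\gr^0)(-1),$$
and we let $\kappa_1\in H^1(\chi(1))$ and $\kappa_2\in H^1(\Hom(\gr^2,\gr^1))$ be the classes of $V^1_\ell$ and $V^2_\ell/V^0_\ell$. Cohomology with $\Z_\ell$-coefficients always means the limit of the cohomology modulo $\ell^m$.

Over $F_0((t))$ we have the flag of 1.1, and $N_b/k_b$ trivializes $\chi$. Thus $\kappa_1$ is an element of the $\ell$-adic completion of $F_0((t))^*$ with $t$-adic order $k_b$.

\begin{proposition}\label{const}
The series $q_b$ lies in $F_0((t))$, and its Kummer class is $\kappa_1$ for every $\ell$.
\end{proposition}

\begin{proof}
Put $k=k_b$, and write $q_b=ct^k+\cdots$ and $\kappa_1=\kappa\,t^k$. Taking all $\ell$ together, $\kappa$ lies in $H^1(F_0,\hat\Z(1))$. By (\ref{eta}), and since $1+tF_0[[t]]$ is divisible, it suffices to show that $c\in F_0^*$ and that $\kappa$ is its class.

Let $\Psi$ denote the limit at the tangent vector $d/dt$, with its mixed Hodge structure and its Galois action. The extension $\Psi V^1$ has Hodge class $c$ and Galois class $\kappa$. Take an elliptic curve $E$ over $\Q(t)$ with split multiplicative reduction at $t=0$ and $j=1/t$. Its Tate parameter is $t+\cdots$, so both classes of $\Psi H^1(E)$ are trivial. Let $f_1,f_2$ be a basis of $\Psi H^1(E)$ with $Nf_2=f_1$. The lattice
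$$P=\langle\,\delta_1\otimes f_1,\ \delta_2\otimes f_1-k\,\delta_1\otimes f_2\,\rangle\subset\Psi H^4(X\times E,\Q)$$
is a mixed Hodge substructure, is Galois stable, and is killed by $N$. Its extension classes are again $c$ and $\kappa$.

After substituting $t=s^e$ and passing to a number field $F$, a projective modification of $X\times E$ has a semi-stable model, with special fiber $Z$. By the Clemens-Schmid sequence, the specialization map $H^4(Z,\Q)\to\ker N$ is surjective with kernel of weight $4$. This map is Galois equivariant. Hence $P\otimes\Q$ embeds in $W_2H^4(Z,\Q)$, compatibly with both structures.

We now use Deligne's conjecture on 1-motives, proved in [BRS, Theorem 0.1]. It says that the largest substructure of $H^4(Z,\Q)$ of type $\{(0,0),(0,1),(1,0),(1,1)\}$ is, up to twist, the realization of a 1-motive over $F$, and that the same holds for the $\ell$-adic realizations. After enlarging $F$ to a Galois extension of $F_0$, the lattice $P(1)$ is therefore the realization of a 1-motive $[\Z\to\mathbb G_m]$ over $F$. This means that $c\in F^*$ and that $\kappa|_F$ is the class of $c$.

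The maps from $F^*$ and from $H^1(F_0,\hat\Z(1))$ to $H^1(F,\hat\Z(1))$ are injective. So $c$ is invariant under $\Gal(F/F_0)$, and its class over $F_0$ is $\kappa$.
\end{proof}

The numbers $k_b,m_b$ can be read from the $V_\ell$, and we have characterized $q_b$ and $Y_b$ algebraically. Hence
\begin{equation}\label{gal}
\rho(\sigma b)=\rho(b),\qquad n_d(\sigma b)=\sigma(n_d(b))\qquad\text{for }\sigma\in\Gal(\overline\Q/\Q).
\end{equation}

\section{$p$-adic Theory}

{\bf 3.1. The Tate parameter of a degenerate fiber.} Let $x$ be a special point, $L=\cH(x)$, and $H_\ell=V_{\ell,x}\otimes\Q$. The residue field of $L$ is finitely generated, so we may speak of weights. For $Q\in L^*$ let $K_\ell(Q)$ be the Kummer extension of $\Q_\ell$ by $\Q_\ell(1)$.

\begin{proposition}\label{tate}
Suppose that $N(x)^3\neq0$ for one $\ell\neq p$. Then the same holds for all $\ell\ne p$. There are a finite extension $L'/L$ and $Q\in L'^*$ with $v(Q)>0$ such that, for every prime $\ell$ including $p$, $K_\ell(Q)(-1)$ embeds in $H_\ell$ over $L'$. The group $\Gal(\overline L/L)$ acts on the resulting line $\Q_\ell\subset H_\ell$ through $\pm1$.
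\end{proposition}

\begin{proof}
We use the equivariant form of de Jong's theorem ([dJ], with Gabber's refinement [Vi, 4.4.1]). It provides a finite Galois extension $L'/L$, a projective strictly semi-stable scheme ${\cal X}$ over $\cO_{L'}$ with generic fiber $X'$, and a finite group $\tilde G$ acting on ${\cal X}$ and on $L'$, such that $X'/\tilde G\to X_L$ is birational. Let $G$ be the kernel of $\tilde G\to\Gal(L'/L)$.

Let $\varpi$ be a uniformizer of $L'$ and $k$ the residue field. Let $Y$ be the special fiber, $Y^{(j)}$ the disjoint union of its $(j+1)$-fold intersections, and $\Delta$ the dual complex. We may assume that the strata are geometrically connected. For an abelian group $A$ one has $H^3(Y_{Zar},A)=H^3(\Delta,\Z)\otimes A$.

{\it Step 1: weights.} Write $H^3(X'_{\overline L},\Q_\ell)^G=H_\ell\oplus P_\ell$. Over a dense open subset $X'\to X_{L'}$ is a $G$-torsor. In the cohomology of this subset $H_\ell$ and $H_\ell\oplus P_\ell$ have the same image, namely the part of lowest weight. So $P_\ell$ is a subquotient of $H^1(-1)$ of a smooth projective surface. For $\ell\neq p$ it has weights $\geq2$ and is killed by $N^2$. For $\ell=p$ it has no Hodge-Tate weight $0$.

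In the weight spectral sequence of ${\cal X}$ [RZ] the weights of $H^3$ lie in $[0,6]$. The operator $N^3$ is the natural map $H_3(\Delta,\Q_\ell)\to H^3(\Delta,\Q_\ell)$ from weight $6$ to weight $0$. It is bijective, since the standard form on rational 3-chains is positive definite. For the given $\ell$ the weights of $H_\ell$ must be $0,2,4,6$. Hence
\begin{equation}\label{wt}
\dim H^3(\Delta,\Q)^G=1,\qquad {\rm coker}\big(H^1(Y^{(1)}_{\overline k},\Q_\ell)\to H^1(Y^{(2)}_{\overline k},\Q_\ell)\big)^G=0 .
\end{equation}
Here and below $G$ acts also on the orientations of simplices. The first equality shows that $N^3\ne0$ on $H_\ell$ for all $\ell\neq p$. Let $\gamma$ be a nonzero $G$-invariant integral 3-cycle on $\Delta$, which we also regard as a cochain. For $\ell\neq p$ its class spans ${\rm Im}\,N^3\subset H_\ell$.

{\it Step 2: the class of $\gamma$ is nonzero in $H_p$ and in $H^3(X',\cO)$.} For this we may extend $L'$ so that $k$ is algebraically closed. The $p$-adic weight spectral sequence degenerates rationally at $E_2$ ([Mo], [N]), so $\gamma$ is nonzero in rational log crystalline cohomology. By [CK], $H^3_{A_{inf}}({\cal X})[1/p]$ is a finite free $A_{inf}[1/p]$-module. It specializes to log crystalline cohomology, and its extension to $W(\hat{\overline L}{}^\flat)[1/p]$ is that of $p$-adic \'etale cohomology.

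These comparisons come from maps of complexes of sheaves on $Y$ that respect the unit sections, so they respect the classes of $\gamma$. Thus $\gamma\neq0$ in $H^3(X'_{\overline L},\Q_p)$. Being Galois invariant, it lies in $H_p$. By the primitive comparison theorem [S1, 5.1] it remains nonzero in the pro-\'etale cohomology of $\hat\cO$. Hence it is nonzero in $H^3(X',\cO)$, and it spans the line $H^3(X',\cO)^G$.

The finite group $\tilde G$ preserves $\Q\gamma$. This will give the last assertion of the proposition.

{\it Step 3: construction of $Q$.} Let $\cO$ now be the structure sheaf of the formal completion of ${\cal X}$. On $Y_{Zar}$ put $M=\cO[1/p]^*$ and $M_Y=M/(1+\varpi\cO)$. We claim that
\begin{equation}\label{van}
Q\otimes\gamma=0\ \text{ in }H^3(Y,M)\quad\text{for some $Q\in L'^*$ with }v(Q)>0.
\end{equation}
The sheaf $M_Y$ is an extension of $\bigoplus\Z_{Y_i}$ by $\cO_Y^*$, where the $Y_i$ are the components of $Y$. Let $M^{(j)}$ be its restriction to $Y^{(j)}$, pushed out along $\cO_Y^*\to\cO^*_{Y^{(j)}}$. The $M^{(j)}$ form a Mayer-Vietoris resolution of $M_Y$, with differential $\delta$. So there is a spectral sequence $E_1^{j,i}=H^i(Y^{(j)},M^{(j)})\Rightarrow H^{i+j}(Y,M_Y)$.

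On each triple curve $Z$ consider the divisor
$$A_Z=\sum_{\sigma\in Z}[\sigma:Z]\,\gamma(\sigma)\,\sigma,$$
where $\sigma$ runs over the quadruple points and $[\sigma:Z]=\pm1$ is the incidence number. It has degree $0$ because $\gamma$ is a cycle, and the collection $(A_Z)$ is $G$-invariant. By (\ref{wt}), $\sum_{g\in G}g$ kills the cokernel of the map of abelian varieties $\Pic^0Y^{(1)}\to\Pic^0Y^{(2)}$. After replacing $\gamma$ by a multiple, there is therefore a line bundle ${\cal L}$ on $Y^{(1)}$ with $\delta{\cal L}|_Z\simeq\cO_Z(A_Z)$ for all $Z$.

Let $s_Z$ be a rational section of $\delta{\cal L}|_Z$ with divisor $A_Z$. At $\sigma$ write $\varpi=x_0x_1x_2x_3$, where the $x_i$ are equations of the four components. Each of the four triple curves through $\sigma$ has one of the $x_i$ as a local coordinate, and $x_i$ is a section of $M$. So $s=(s_Z)$ trivializes the $M^{(2)}$-torsor induced by $\delta{\cal L}$. The element $d_2({\cal L})$ is then represented, up to sign, by
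$$(\delta s)_\sigma=c_\sigma(x_0x_1x_2x_3)^{\gamma(\sigma)}=c_\sigma\varpi^{\gamma(\sigma)},\qquad c_\sigma\in k^*.$$
Hence $\varpi\otimes\gamma\in H^3(Y,M_Y)$ comes from $H^3(\Delta,k^*)$. In $H^3(Y,M)$ it therefore comes from $H^3(\Delta,\cO_{L'}^*)\oplus H^3(Y,1+\varpi\cO)$.

Tensor with $\Q$ and average over $G$. The first summand becomes $\cO_{L'}^*\otimes\Q\gamma$. The logarithm identifies the second with $H^3(X',\cO)^G=L'\gamma$, which is the image of $(1+\varpi\cO_{L'})\otimes\Q\gamma$. So $\varpi^n\otimes\gamma=w\otimes\gamma$ for some $n>0$ and $w\in\cO_{L'}^*$. Then $Q=\varpi^n/w$ satisfies (\ref{van}).

{\it Step 4.} Pull (\ref{van}) back to the \'etale site of the analytic generic fiber and apply the Kummer sequence. We get $(Q)\cup\gamma=0$ in $H^4(X',\mu_n)$ for every $n$. By the Hochschild-Serre spectral sequence, the map $\gamma:\Q_\ell(1)\to H_\ell(1)$ kills $(Q)\in H^1(L',\Q_\ell(1))$. So it extends to a map $K_\ell(Q)\to H_\ell(1)$. Since $\gamma\neq0$ and $K_\ell(Q)$ is not split, this map is injective.
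\end{proof}

The plane $K_\ell(Q)(-1)$ is isotropic, since its determinant is not $\Q_\ell(-3)$. By duality, $V_{\ell,x}$ has a flag whose quotients are $\gr^i\simeq\Z_\ell(-i)$ over $L'$. Such a flag is unique, hence stable under $\Gal(\overline L/L)$. We call it the {\it canonical flag}. For $\ell\neq p$ it consists of the kernels of the powers of $N(x)$.

{\bf 3.2. The shape of a domain.} From now on $\Omega$ is the domain of a cusp and $\Omega^\circ=\Omega-S$.

\begin{lemma}\label{dom}
The domain $\Omega$ exists, and it is a connected component of the complement of a finite set $\Sigma$ of points of type 2. If $b\in S\cap\Omega$ is not a cusp, then $N_b=0$. For $\ell\neq p$:

a) the canonical flags form a flag of local systems in $V_\ell|_{\Omega^\circ}$;

b) on a short segment of $\Omega$ ending at $z\in\Sigma$, and after passing to a finite cover, $N(x)$ is a horizontal map multiplied by the distance from $x$ to $z$.
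\end{lemma}

\begin{proof}
The assertions descend along finite \'etale covers of $C$ and finite extensions of $\Q_p$. So we may assume that $V/\ell^2V$ is constant and that $(\oC,S)$ has a regular split strictly semi-stable model. The monodromy group of $V_\ell$ is then pro-$\ell$. Hence $V_\ell$ is tame along the normal crossing divisor formed by the special fiber and the closure of $S$.

Let $y$ be a closed point of the special fiber, and $f_i$ the one or two local equations of this divisor at $y$. By Abhyankar's lemma and Grothendieck's monodromy theorem, the inertia at $y$ acts through commuting nilpotent operators $N_i$. Conjugation by Frobenius multiplies each $N_i$ by $|k(y)|$. For every special point $x$ that reduces to $y$, or to the generic point of a component through $y$,
$$N(x)=\sum v(f_i(x))\,N_i .$$

Suppose that some linear combination $N_0$ of the $N_i$ has $N_0^3\neq0$. This is the case if a cusp reduces to $y$. The $N_i$ commute with $N_0$, so they are polynomials in $N_0$. The action of Frobenius shows that they are multiples of $N_0$. Thus $N(x)=\lambda(x)N_0$, where $\lambda$ is a nonzero linear form in the $v(f_i(x))$.

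If the tube of $y$ is an annulus or a punctured disk, $\lambda$ is an affine function on its skeleton, and it vanishes at no more than one point of type 2 on the skeleton. Let $\Sigma$ consist of these points and of the nondegenerate vertices of the model. On each component of the complement of $\Sigma$, either all special points are degenerate or none is. This proves everything except a).

The kernels of the powers of $N_0$ are stable under the local fundamental group at $y$. So, on the cover that trivializes $V/\ell^mV$, the canonical flag of $x$ modulo $\ell^m$ depends only on the reduction of $x$ in the normalized model. It is also the same for a closed point and for the generic point of a degenerate component through it. Hence it is locally constant.
\end{proof}

{\bf 3.3. The flag for $\ell=p$.}

\begin{lemma}\label{ht}
The canonical flags form a flag of local systems in $V_p|_{\Omega^\circ}$.
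\end{lemma}

\begin{proof}
The sheaf $V_p\otimes\hat\cO$ on the pro-\'etale site has the relative Hodge-Tate filtration by subbundles, with successive quotients $F^i/F^{i+1}\otimes\hat\cO(-i)$, $i=0,\dots,3$ ([S1], [CS, 2.2]). Let $U\subset\Omega^\circ$ be a small affinoid, and $\tilde U\to U$ a Galois tower of finite \'etale covers that is affinoid perfectoid and trivializes $V_p$. The filtration defines a continuous equivariant map from the Berkovich space of $\tilde U$ to that of the flag variety $Fl$.

At a special point $x$ put $\mathbf C=\widehat{\overline{\cH(x)}}$. By Tate's theorem there are no nonzero Galois equivariant linear maps $\mathbf C(i)\to\mathbf C(j)$ for $i\neq j$. So the Hodge-Tate filtration at $x$ is the canonical flag tensored with $\mathbf C$.

Thus the points of $\tilde U$ over special points map to $Fl(\Q_p)$. They are dense and $Fl(\Q_p)$ is compact, so all of $\tilde U$ maps to $Fl(\Q_p)=Fl(\Z_p)$. The induced maps to $Fl(\Z/p^m)$ are locally constant and equivariant, and they define the flag.
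\end{proof}

{\bf 3.4. The $p$-adic canonical coordinate.} We now have $\epsilon,\chi,\kappa_1,\kappa_2$ on $\Omega^\circ$ for every $\ell$. Near a cusp $b$ the flag is stable under $T_b$, so it is the flag of 1.1. If $\chi$ is trivialized, then duality gives $\Hom(\gr^2,\gr^1)=\epsilon^2(1)$.

\begin{proposition}\label{fin}
The local systems $\chi$ and $\epsilon^2$ have unique trivializations for which $\kappa_1$ and $\kappa_2$ have orders $k_b$ and $m_b$ at every cusp $b\in\Omega$. There is a finite morphism $q:\Omega\to D$ whose Kummer class is $\kappa_1$ for every $\ell$ and whose zeros are the cusps. Theorem \ref{th2} b) holds.
\end{proposition}

\begin{proof}
The trivializations and $q$ will be unique, so we may work over a finite Galois extension $K$ of $\Q_p$ and on one component of $\Omega_K$, which we still call $\Omega$. For $K$ large, $\Omega^\circ$ retracts onto a skeleton $\Gamma$ with finitely many vertices and edges. Among the edges we count those leading to points of $S$ or of $\Sigma$. We call an affinoid {\it standard} if it is the preimage of a compact connected subgraph, other than a point, obtained by cutting edges at interior points of type 2. Standard affinoids exhaust $\Omega^\circ$.

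{\it Step 1: Kummer theory on a standard affinoid $U$.} The group $\Pic U$ is a quotient of $\Pic\oC_K$ in which the divisors supported off $U$ vanish. After a finite extension these divisors include a point and an open subgroup of the compact group of points of the Jacobian. So $\Pic U$ has finite exponent, and $H^1(U,\Z_\ell(1))$ is the $\ell$-adic completion of $\cO(U)^*$.

The functions $x\mapsto v(f(x))$, $f\in\cO(U)^*$, are affine on the edges and form a finitely generated free group $\Lambda$. Let $A$ be the kernel of $\cO(U)^*\to\Lambda$. Its elements have constant reduction, so the quotient of $A$ by $1+p^2\cO^+(U)$ has finite exponent. Hence $A=\varprojlim A/A^n$, and we get an exact sequence
\begin{equation}\label{kum}
1\to A\to H^1(U,\hat\Z(1))\to\Lambda\otimes\hat\Z\to0 .
\end{equation}
In particular, every class in $H^1(U,\Z_\ell(1))$ is a finite $\Z_\ell$-linear combination of units.

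{\it Step 2: the valuation of $\kappa_1$.} At a special point $x$ the character $\chi$ has finite order. The valuation of $\kappa_1$ is a Galois invariant vector $h_\ell(x)\in\chi_x\otimes\Q$, and it is nonzero by Proposition \ref{tate}. So $\chi$ is trivial at $x$. By the same proposition, so is $\epsilon^2$.

A finite Galois cover that splits over all special points is a topological cover, because a stabilizer of any point also fixes a point of type 2. Hence $\chi$ and $\epsilon^2$ come from local systems on $\Gamma$. By Step 1, applied to simply connected $U$, the section $h_\ell$ is affine along each edge, including its endpoints in $\Gamma$.

{\it Step 3: independence of $\ell$.} Let $x$ be an interior point of type 2 of an edge, and take $L'$ and $Q$ from Proposition \ref{tate}. Choose a tangent direction for $L'$ above one along the edge, and let $\partial f$ be the slope of $v(f)$ in this direction. The homomorphisms $v,\partial:L'^*\to\Q$ have discrete images, so they extend to the $\ell$-adic completions. Since $\kappa_1$ is a nonzero multiple of $(Q)$ over $L'$,
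$$h_\ell'(x)/h_\ell(x)=\partial Q/v(Q).$$
This number is rational and independent of $\ell$.

So along an edge the ratios $h_\ell(x')/h_\ell(x)$ are rational and independent of $\ell$. They are positive, since a zero of this affine function would be a point of type 2. The holonomy of $\chi$ around a loop of $\Gamma$ is a product of such ratios. It is thus a positive rational number that is a unit in every $\Z_\ell$, so it equals $1$.

Trivialize $\chi$ so that $\kappa_1$ has order $k_a$ at one cusp $a$. Then $h_\ell$ has slope $k_a$ on the edge leading to $a$. It follows that all the $h_\ell$ are one positive function $h$ with rational values. At any cusp $b$ the slope of $h$ is $k_b$ times a unit of $\Z_\ell$ for every $\ell$. As $h>0$, this slope is $k_b$. By Lemma \ref{dom}, the slope at the other points of $S$ is $0$, and $h$ tends to $0$ at $\Sigma$.

{\it Step 4: the function $q$.} On a standard affinoid, $h$ is rational and lies in $\Lambda\otimes\Z_\ell$ for all $\ell$, so $h\in\Lambda$. By (\ref{kum}), there is a unique unit with class $\kappa_1$ for all $\ell$. These units glue to a function $q$ on $\Omega^\circ$ with $v(q)=h>0$. Being bounded, $q$ extends to $\Omega$, and its zeros are the cusps. Since $|q|\to1$ at the boundary, $q:\Omega\to D$ is proper. It is nonconstant, hence finite.

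{\it Step 5: the degree.} Let $g_\ell$ be the valuation of $\kappa_2$. It is a section of $\epsilon^2\otimes\Q$, affine along each edge. The existence of $V^2_\ell$ gives $\kappa_1\cup\kappa_2=0$. For $x$ as in Step 3, the Merkurjev-Suslin theorem [MS] then shows that $\{\kappa_1,\kappa_2\}=0$ in $K_2(\cH(x))/\ell^m$ for all $m$.

The tame symbol, followed by the order of vanishing in the direction of the edge, sends $\{f_1,f_2\}$ to a fixed nonzero multiple of $v(f_1)\partial f_2-v(f_2)\partial f_1$. Therefore $hg_\ell'=h'g_\ell$, and $g_\ell/h$ is a horizontal section of $\epsilon^2\otimes\Q$ on $\Gamma$. Near a cusp $b$ it is $m_b/k_b$ times a generator of $\epsilon^2$.

So $\epsilon^2$ is trivial, and $\rho(b)/\rho(a)$ is a unit at every $\ell$. Hence $\rho(b)=\rho(a)$, and $g_\ell/\rho(a)h$ is the required trivialization. By (\ref{gal}) the degree is also the same on the other components of $\Omega_K$. Finally, $T_b$ acts on all $\gr^i$ by the same sign. If $N_b=0$, it has finite order and so equals $\pm1$.
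\end{proof}

{\bf 3.5. Divisibility of Kummer classes.} Let $D^*=D-\{0\}$, with coordinate $q$. Over a finite extension $K$ of $\Q_p$ every line bundle on $D^*$ is trivial [La], and the group of units is $K^*\times q^\Z\times(1+q\cO_K[[q]])$. So every class in $H^1(D^*,\Z_p(1))$ can be written uniquely as
\begin{equation}\label{prod}
c\,q^n\prod_{d\geq1}(1-q^d)^{a_d},\qquad c\in H^1(\Q_p,\Z_p(1)),\quad n,a_d\in\Z_p .
\end{equation}
Let $0\to\Z_p(1)\to\cK\to\Z_p\to0$ be the Kummer extension of $q$.

\begin{proposition}\label{div}
If the class (\ref{prod}) lifts to $H^1(D^*,\cK^{\otimes2}(1))$, then $a_d\in d^2\Z_p$ for all $d$.
\end{proposition}

\begin{proof}
Fix an isomorphism $\psi:\Q_p/\Z_p\to\mu_{p^\infty}$. Let $D_m^*$ be the cover of $D^*$ obtained by adjoining $\mu_{p^m}$ and $q^{1/p^m}$, and put
$$U_m=1+q^{1/p^m}\Z_p[\mu_{p^m}][[q^{1/p^m}]].$$
The Galois group of the tower is the group of maps $g(y)=uy+w$ with $u\in\Z_p^*$, $w\in\Z_p$. It acts on functions and on the natural basis $e_0,e_1$ of $\cK$ by
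$$g\zeta=\zeta^u,\qquad gq^\alpha=\psi(\alpha w)q^\alpha,\qquad ge_0=ue_0,\qquad ge_1=e_1+we_0 .$$

We first define a substitute for the divisor of $f\in U_m$ along the roots of unity, which lie outside the disk. Fix $d$ prime to $p$. Write $\log f=\sum c_\alpha(f)q^\alpha$, and let $\tr:\Q_p(\mu_{p^\infty})\to\Q_p$ be the trace normalized by $\tr1=1$. For $y\in\Q_p$ put
$$r_f(y)=-\Big(1-\frac1p\Big)\sum_{\alpha\in dp^\Z}\tr\big((\psi(-\alpha y)-1)\,c_\alpha(f)\big).$$
The sum is finite. It is additive in $f$ and independent of $m$. Since $\tr$ is Galois invariant,
\begin{equation}\label{equiv}
r_{gf}(y)=r_f(g^{-1}y)-r_f(g^{-1}0).
\end{equation}

Take $f=1-\psi(\beta y_0)q^\beta$, where $\beta=d'p^k$ and $d'$ is prime to $p$. If $d'\nmid d$, then $r_f=0$. If $d'\mid d$ and $\alpha=dp^i$, then $c_\alpha=-(d'/d)p^{k-i}\psi(\alpha y_0)$ for $i\geq k$, and $c_\alpha=0$ for $i<k$. Now $\tr\psi(z)$ equals $1$, $-1/(p-1)$ or $0$ according as $v(z)\geq0$, $v(z)=-1$ or $v(z)<-1$. Hence, for large $I$,
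$$\Big(1-\frac1p\Big)\sum_{i=k}^Ip^{k-i}\tr\psi(dp^iz)={\bf 1}_{p^{-k}\Z_p}(z)-p^{k-I-1},$$
and therefore
\begin{equation}\label{ball}
r_f(y)=\frac{d'}d\big({\bf 1}_B(y)-{\bf 1}_B(0)\big),\qquad B=y_0+p^{-k}\Z_p .
\end{equation}
The ring $\Z_p[\mu_{p^m}]$ is spanned by roots of unity. So modulo any power of $q$, every element of $U_m$ is a product of $\Z_p$-powers of such binomials. It follows that $r_f$ takes values in $\Z_p$ for all $f\in U_m$.

Restrict the given lift to $D_m^*$ and project the units to $U_m$. This gives a Galois invariant element of $U_m\otimes\cK^{\otimes2}/p^m$. Apply $r$ and pass to the limit over $m$. We obtain a function
$$R=\sum R_{ij}\,e_i\otimes e_j,\qquad R_{ij}:\Q_p\to\Z_p,$$
in which $R_{11}=r_f$ for $f=\prod_n(1-q^n)^{a_n}$. By (\ref{equiv}), $R(gy)=gR(y)-gR(g^{-1}0)$. Taking the coefficient of $e_0\otimes e_0$ gives
$$R_{00}(uy)=u^2R_{00}(y),$$
$$R_{00}(y\pm1)=R_{00}(y)\pm\big(R_{01}(y)+R_{10}(y)\big)+R_{11}(y)+c_\pm,$$
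with $c_\pm$ independent of $y$.

Let $y=p^{-j}$ with $j\geq1$. Then $y\pm1=(1\pm p^j)y$, so both formulas compute $R_{00}(y\pm1)$. Adding the results for the two signs, we get
$$2R_{11}(p^{-j})=2p^{2j}R_{00}(p^{-j})-c_+-c_- .$$
Hence $R_{11}(p^{-j})-R_{11}(p^{-j-1})\in p^{2j}\Z_p$, also for $p=2$. By (\ref{ball}) this difference is $\sum_{d'\mid d}(d'/d)\,a_{d'p^j}$. Induction on $d$ gives $a_{dp^j}\in p^{2j}\Z_p$.
\end{proof}

\section{Comparison}

{\bf 4.1. The complex and $p$-adic functions agree.} Take $\ell=p$. On a standard affinoid $\kappa_2$ is a $\Z_p$-linear combination of units, so $\dlog\kappa_2$ is an analytic 1-form on $\Omega^\circ$. Put
$$Y_\Omega=\dlog\kappa_2/\dlog q .$$

\begin{proposition}\label{comp}
At each cusp $b\in\Omega$ the expansions of $q$ and $Y_\Omega$ are $q_b$ and $Y_b$. On $\Omega^\circ$ the zeros of $dq$ are those of the Kodaira-Spencer map.
\end{proposition}

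\begin{proof}
Let $K$ be a finite extension of $\Q_p$ over which $b$ is rational. By Propositions \ref{const} and \ref{fin}, $q$ and $q_b$ have the same Kummer classes over $K((t))$. So they have the same leading term.

We use the functor $D_{dR}$ from de Rham local systems to filtered connections. It is an exact tensor functor that commutes with pullback [LZ, 3.9], and it takes $V_p\otimes\Q$ to $H^3_{DR}(X/C)$ [S1, 8.8]. It takes the Kummer extension of a unit $f$ to the extension with connection form $\pm\dlog f$. Apply it to the flag, on a cover that trivializes $\epsilon$. We get an analytic standard basis whose first two forms are nonzero constant multiples of $\dlog q$ and $\dlog\kappa_2$. As in 2.1, its third form, which is the Kodaira-Spencer map, is a nonzero constant multiple of the first. This proves the last assertion.

On a small punctured disk around $b$, the character $\epsilon$ becomes trivial after enlarging $K$ and adjoining $s=t^{1/2}$. On a still smaller one the connection is meromorphically equivalent to $d+N\,ds/s$, with $N$ a nilpotent Jordan block. A horizontal Laurent series $\sum v_js^j$ satisfies $(j+N)v_j=0$, so it is constant. Applying this to the successive quotients, we see that the flag, and with it the standard basis, is meromorphic at $b$.

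By the uniqueness in 2.1, $\dlog q$ and $\dlog\kappa_2$ are multiples of $\eta_1$ and $\eta_2$. Their residues are $k_b$ and $m_b$. We conclude by (\ref{eta}).
\end{proof}

{\bf 4.2. Proofs of the theorems.}

{\bf Proof of Theorem \ref{th2}.} Parts a) and b) follow from Propositions \ref{fin} and \ref{comp}.

For c), the local system $V_p\otimes\epsilon^{-1}$ has trivial monodromy at the points of $S\cap\Omega$ other than cusps. So it extends to $\Omega^*=q^{-1}(D^*)$. The rank two step of its flag is isomorphic to $q^*\cK(-1)$ on each standard affinoid. These isomorphisms of extensions are unique, as $H^0(\Z_p(1))=0$, so they glue and descend to $\Q_p$. Duality and the trivialization of $\epsilon^2$ then give an exact sequence
$$0\to q^*\cK(-1)\to V_p\otimes\epsilon^{-1}\to q^*\cK^\vee(-2)\to0 .$$
Its class in $H^1(\Omega^*,q^*\cK^{\otimes2}(1))$ lifts $\pm\kappa_2$.

Apply the trace for the finite flat map $q:\Omega^*\to D^*$ [Be, 5.4]. The trace of $\kappa_2$ lifts to $H^1(D^*,\cK^{\otimes2}(1))$. If we write it in the form (\ref{prod}), then $a_d\in d^2\Z_p$ by Proposition \ref{div}. On Kummer classes the trace is the norm, so
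$$\sum_{x\in\Omega:\;q(x)=q}Y_\Omega(x)=n-\sum_{d\ge1}d\,a_d\frac{q^d}{1-q^d}.$$
By Proposition \ref{comp}, near $q=0$ the left side is the sum of the series (\ref{inst}) over the cusps in $\Omega$. Thus $\sum_bn_d(b)=-a_d/d^2\in\Z_p$. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{th1}.} By (\ref{gal}) the sum is rational. For each $p$, the domains partition the set of cusps of degree $\rho$, by Theorem \ref{th2} b). By Theorem \ref{th2} c) the sum lies in $\Z_p$. \hfill$\square$

\medskip
{\bf Proof of Theorem \ref{th3}.} Rationality follows from Proposition \ref{const} and (\ref{gal}). Let $\Omega$ be the domain of $a$ at $p$. In a) and b) let $B$ be the residue disk of $a$.

a) For $\ell\ne p$ the sheaf $V_\ell\otimes\Q$ is lisse on ${\rm Spec}\,\Z_p((t))$. By Abhyankar's lemma, $N(x)=v(t(x))N_a$ at the special points of $B$, and $N(x)=0$ at its boundary point. Hence $\Omega=B$. The map $q:B\to D$ has degree $k_a=1$, so it is an isomorphism of open disks, and $q_a\in t\,\Z_p[[t]]^*$.

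b) The proper maps $q_a:B\to D$ and $q:\Omega\to D$ agree on the component $W$ of $B\cap\Omega$ that contains $a$. Let $z$ be a point of the closure of $W$ lying in $B$ or in $\Omega$. For some $r<1$ it lies in the closure of $W\cap\{|q|\leq r\}$. By properness it lies in both $B$ and $\Omega$, hence in $W$. So $W$ is open and closed in both, and $\Omega=B$. Thus $q$ has only one zero, $a$ is the only cusp in $\Omega$, and Theorem \ref{th2} c) applies.

c) Let $p>\delta$. By Theorem \ref{th2} b) and Proposition \ref{comp}, $\Omega^*\to D^*$ is \'etale of degree at most $\delta$. So its Galois closure has degree prime to $p$. It is geometrically connected, since $\Omega$ contains the rational point $a$. Hence it is geometrically a Kummer cover [Be, 6.3.5], and $a$ is the only cusp in $\Omega$. Again Theorem \ref{th2} c) applies.

d) For every $p$, Theorem \ref{th2} shows that $q:\Omega\to D$ is an isomorphism and that $\infty\notin\Omega$. So $t/q$ is a unit on $D$ with constant term $1$, and it lies in $1+q\Z_p[[q]]$. Therefore $t\in q+q^2\Z[[q]]$, and the inverse series is integral too. \hfill$\square$

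\medskip
{\bf 4.3. The summation cannot be dropped for all lattices.} Take the quintic family with its standard lattice $V$ and its small cusp $a$, where $n_1=2875$ and $n_2=609250$ ([COGP], [M]). Near $a$ put $V'=\exp(N_a/2)V$. This lattice is unimodular, and $V'_\ell=V_\ell$ for odd $\ell$.

Let $\sigma$ be an element of the Galois group of $\Q((t))$, with cyclotomic character $u\in\Z_2^*$. Then
$$\sigma V_2'=\exp(uN_a/2)V_2=\exp(N_a/2)\,T_a^{(u-1)/2}V_2=V_2' .$$
So the stabilizer of $V_2'$ in the arithmetic fundamental group defines a finite cover of $C$ over $\Q$ with an unramified rational point $a'$ above $a$. On this cover $V'$ is a lattice in the sense of 1.1, and $a'$ is a small cusp.

The vector $\delta_2$ is replaced by $\delta_2+\delta_1/2$. Hence $q_{a'}=-q_a$, while the Yukawa function is unchanged. Comparing coefficients gives
$$n_2(a')=609250+2875/4\notin\Z .$$
Thus for general lattices Theorem \ref{th1} is false without the sum. For the standard lattice of a Calabi-Yau family, the $p$-integrality of $n_d(a)$ remains open when the domain of $a$ contains a second cusp. A proof would have to use a property of $R^3\pi_*\Z$ that other lattices do not share.

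\begin{center}{\bf REFERENCES}\end{center}

[BRS] L. Barbieri-Viale, A. Rosenschon, M. Saito, {\it Deligne's conjecture on 1-motives}, Ann. of Math. 158 (2003).

[BD] A. Beilinson, P. Deligne, {\it Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, Proc. Sympos. Pure Math. 55, Part 2 (1994).

[Be] V. Berkovich, {\it \'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IHES 78 (1993).

[BV] F. Beukers, M. Vlasenko, {\it On $p$-integrality of instanton numbers}, arXiv:2109.10427.

[COGP] P. Candelas, X. de la Ossa, P. Green, L. Parkes, {\it A pair of Calabi-Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991).

[CS] A. Caraiani, P. Scholze, {\it On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

[CK] K. \v Cesnavi\v cius, T. Koshikawa, {\it The $A_{inf}$-cohomology in the semistable case}, Compositio Math. 155 (2019).

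[D] P. Deligne, {\it Local behavior of Hodge structures at infinity}, AMS/IP Stud. Adv. Math. 1 (1997).

[G] A. Givental, {\it Equivariant Gromov-Witten invariants}, Internat. Math. Res. Notices (1996).

[IP] E. Ionel, T. Parker, {\it The Gopakumar-Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

[dJ] A. J. de Jong, {\it Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

[KSV] M. Kontsevich, A. Schwarz, V. Vologodsky, {\it Integrality of instanton numbers and $p$-adic B-model}, Phys. Lett. B 637 (2006).

[KS] M. Kontsevich, Y. Soibelman, {\it Affine structures and non-Archimedean analytic spaces}, Progr. Math. 244 (2006).

[KR] C. Krattenthaler, T. Rivoal, {\it On the integrality of the Taylor coefficients of mirror maps}, Duke Math. J. 151 (2010).

[La] M. Lazard, {\it Les z\'eros des fonctions analytiques d'une variable sur un corps valu\'e complet}, Publ. Math. IHES 14 (1962).

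[LY] B. Lian, S.-T. Yau, {\it Mirror maps, modular relations and hypergeometric series I}, arXiv:hep-th/9507151.

[LZ] R. Liu, X. Zhu, {\it Rigidity and a Riemann-Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).

[MS] A. Merkurjev, A. Suslin, {\it $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR 46 (1982).

[Mo] A. Mokrane, {\it La suite spectrale des poids en cohomologie de Hyodo-Kato}, Duke Math. J. 72 (1993).

[M] D. Morrison, {\it Mirror symmetry and rational curves on quintic threefolds: a guide for mathematicians}, J. Amer. Math. Soc. 6 (1993).

[N] Y. Nakkajima, {\it $p$-adic weight spectral sequences of log varieties}, J. Math. Sci. Univ. Tokyo 12 (2005).

[RZ] M. Rapoport, T. Zink, {\it \"Uber die lokale Zetafunktion von Shimuravariet\"aten}, Invent. Math. 68 (1982).

[RX] W. Raskind, X. Xarles, {\it On $p$-adic intermediate Jacobians}, Trans. Amer. Math. Soc. 359 (2007).

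[S1] P. Scholze, {\it $p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

[S2] P. Scholze, {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

[Sti] J. Stienstra, {\it Ordinary Calabi-Yau-3 crystals}, Fields Inst. Commun. 38 (2003).

[Vi] I. Vidal, {\it Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. 13 (2004).

[Vo] V. Vologodsky, {\it On the $N$-integrality of instanton numbers}, arXiv:0707.4617.

\end{document}
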